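\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\qed}{\mbox{}\quad\nolinebreak\hfill$\Box$\smallskip}
\newenvironment{proof}{\noindent{\it Proof} :}{\qed}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Mer}{{\cal M}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bp}{{\bf p}}
\newcommand{\val}{{\rm val}}

\title{On differential equations in dynamical families: the Mandelbrot set and the absence of Manin kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the conformal map from the complement of the Mandelbrot set onto the complement of the closed unit disc satisfies no algebraic differential equation. More generally, we decide this question for every family of monic polynomials over the affine line with a marked point. We also show that, for a rational map over a complex function field which is neither isotrivial nor Latt\`es, an algebraic differential equation has only finitely many solutions that are preperiodic, or of small canonical height. Such a map therefore has no ``Manin kernel''.
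\end{abstract}

\noindent 2020 Mathematics Subject Classification 37F46, 12H05 (primary), 34M15, 37P30 (secondary).

\section{Introduction}

This paper is about algebraic differential equations in parameter spaces of complex dynamics. A function is {\em differentially algebraic} if it satisfies a nontrivial algebraic differential equation, and {\em hypertranscendental} otherwise. For the classical functions attached to a single rational map the picture is complete. Ritt \cite{Ritt} found all the differentially algebraic Poincar\'e functions, and Becker and Bergweiler \cite{BB}, using work of Boshernitzan and Rubel \cite{BoR}, did the same for the Schr\"oder, B\"ottcher and Abel functions (see the survey \cite{Fer}, and also \cite{DF}). In particular, the Riemann map of the complement of a connected filled Julia set is hypertranscendental unless the Julia set is a circle or a segment. These results, like those of \cite{ADH} on linear difference equations, all start from a functional equation.

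Our first question is whether the uniformization $\Phi_{\rm Man}$ of the complement of the Mandelbrot set, constructed by Douady and Hubbard \cite{DH}, is hypertranscendental. No such functional equation is available here. The irregularity of the boundary does not decide the matter either: the Riemann map of a component of a cocompact quasi-Fuchsian group is differentially algebraic, although the limit set is in general a fractal curve.

Our second question concerns preperiodic points. By Manin \cite{Manin}, the torsion points of an elliptic curve over a complex function field all satisfy one differential equation. The Kolchin closure of the torsion, the Manin kernel, underlies the approach of Buium \cite{Buium} and Hrushovski \cite{Hr} to Mordell-Lang. We ask which rational maps have the same property, with preperiodic points in place of torsion points.

To our knowledge neither question has been answered before. We prove the following.

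(i) The map $\Phi_{\rm Man}$ and its inverse are hypertranscendental. In fact $\Phi_{\rm Man}$ satisfies no algebraic differential equation with coefficients meromorphic on $\C$ (Corollary \ref{mandelbrot}).

(ii) The same holds for the function $\Phi$ attached to any family of monic polynomials over the affine line with an active marked point, unless all members of the family are conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. In that case $\Phi$ is algebraic (Theorem \ref{main}). This covers the Multibrot sets and the generalized Mandelbrot sets of \cite{BD}. For a constant family it is the theorem of Becker and Bergweiler on the B\"ottcher function of a polynomial at infinity.

(iii) For a rational map over a complex function field which is neither isotrivial nor Latt\`es, a nontrivial algebraic differential equation has only finitely many solutions of sufficiently small canonical height. Moreover every set of tuples of preperiodic points has the same Kolchin closure and Zariski closure (Theorem \ref{small} and Corollary \ref{closure}). Both exclusions are necessary.

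The paper is arranged as follows. Section 2 deals with a single polynomial, and contains the main new ingredient, the ``spanning theorem'' for the inverse branches of a Poincar\'e function. In Section 3 we reduce (i) and (ii) to that theorem. Section 4 is independent of the other two and proves (iii). The reader is expected to know basic complex dynamics, as in \cite{Milnor}. Section 4 also uses some differential algebra \cite{Kolchin} and non-archimedean dynamics \cite{BR}, \cite{Ben}.

We end with a few words on the method and its origins. Magnifying the Mandelbrot set at a Misiurewicz parameter produces a Julia set, read in a linearizing coordinate. This is Tan Lei's similarity theorem \cite{Tan}; see \cite{FG} for general marked families. Differential equations survive such limits, a principle used with Poincar\'e functions in \cite{Berg} and \cite{AB}. In our situation, however, the limit equation is satisfied by the composite of a B\"ottcher function and a Poincar\'e function $L$, and a composite of two hypertranscendental functions can be differentially algebraic. What helps is that the equation holds on every branch of $L^{-1}$. The linear span of the jets of all these branches is invariant under the dynamics. We show that it is therefore algebraic, which eliminates the B\"ottcher function and allows us to quote Ritt. The algebraicity is proved with an auxiliary function in the manner of Schneider and Lang. Poincar\'e functions were used to prove algebraicity of local analytic objects in \cite{DFG}.

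\section{Poincar\'e functions; the case of a single polynomial}

\subsection{Preliminaries}

We use without comment the standard closure properties of differentially algebraic germs (see \cite{BoR}, \cite{Fer}). They form a differential field containing the algebraic functions, and are stable under algebraic extensions, composition and compositional inversion. A germ satisfies a nontrivial equation with rational coefficients if and only if it satisfies one with constant coefficients.

Let $f\in\C[z]$ have degree $d\geq 2$. We write $\Omega$ for its basin of infinity in $\C$, $J=\partial\Omega$ for its Julia set, and
$$g(z)=\lim_{n\to\infty} d^{-n}\log^+|f^n(z)|$$
for its Green function. These do not change when $f$ is replaced by an iterate. The following is classical (\cite{Milnor}, \cite{FG}).

\begin{fact}\label{basic}
(i) $\Omega$ is connected. The set $J$ is compact, uncountable and completely invariant, and it contains infinitely many repelling periodic points. If an open set $U$ meets $J$, then $f^n(U)\supset J$ for all large $n$.\\
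(ii) The function $g$ is positive and harmonic on $\Omega$, vanishes elsewhere, and satisfies $g\circ f=d\,g$. For monic $f$ of given degree it is jointly continuous in $f$ and $z$.\\
(iii) If $q$ is a repelling fixed point with multiplier $\lambda$, there is a unique entire function $L_q$, the {\em Poincar\'e function}, with $L_q(0)=q$, $L_q'(0)=1$ and $L_q(\lambda u)=f(L_q(u))$. When $f$ and $q$ depend holomorphically on a parameter, $L_q(u)$ is jointly holomorphic in the parameter and $u$.
\end{fact}

We call $f$ {\em exceptional} if it is affinely conjugate to $z^d$ or to $\pm T_d$. This happens exactly when $J$ is a circle or a segment, so $f$ is exceptional as soon as one of its iterates is. We need Ritt's theorem only for polynomials.

\begin{fact}[\cite{Ritt}; see also \cite{BB}]\label{ritt}
If the Poincar\'e function of $f$ at a repelling fixed point is differentially algebraic, then $f$ is exceptional.
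\end{fact}

\begin{definition}
A {\em generalized Poincar\'e function} of $f$ with {\em multiplier} $\mu$ is a function $L(u)=L_q(cu^m)$, where $q$ is a repelling fixed point of $f$, $c\in\C^*$, $m\geq1$ and $\mu^m=f'(q)$.
\end{definition}

Such a function is entire and nonconstant, $|\mu|>1$, and
\begin{equation}\label{poincare}
L(\mu u)=f(L(u)).
\end{equation}
If $L$ is differentially algebraic then so is $L_q$, and $f$ is exceptional.

\subsection{The span of the branches}

For the rest of Section 2 we fix a generalized Poincar\'e function $L$ of $f$, with multiplier $\mu$. Let $k\geq 0$ and $D\geq 0$ be integers. Take variables $Z_1,\ldots,Z_{k+1}$ and give $Z_j$ the weight $j$. Let $\nu$ be the number of monomials of weight at most $D$, the monomial $1$ included. Evaluating these monomials at $(L'(u),\ldots,L^{(k+1)}(u))$ defines an entire map
$$\bv:\C\longrightarrow\C^{\nu}.$$

\begin{lemma}\label{cocycle}
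There is a $\nu\times\nu$ matrix $A(z)$ with entries in $\C[z]$, invertible wherever $f'(z)\neq0$, such that $\bv(\mu u)=A(L(u))\,\bv(u)$.
\end{lemma}

\begin{proof}
Differentiating (\ref{poincare}) $j$ times gives
$$L^{(j)}(\mu u)=\mu^{-j}f'(L(u))\,L^{(j)}(u)+R_j\bigl(L(u);L'(u),\ldots,L^{(j-1)}(u)\bigr),$$
where $R_j(z;Z_1,\ldots,Z_{j-1})$ is a polynomial, homogeneous of weight $j$ in the $Z_i$. For fixed $z$, the substitution $Z_j\mapsto\mu^{-j}f'(z)Z_j+R_j$ preserves weights, so it acts on the polynomials of weight at most $D$. It is triangular, hence invertible when $f'(z)\neq0$. Writing the images of the monomials in the monomial basis gives $A(z)$.
\end{proof}

Let $\Mer_z$ be the field of meromorphic germs at $z$.

\begin{definition}
A {\em branch} at $z$ is a holomorphic germ $\psi$ at $z$ with $L\circ\psi={\rm id}$. We denote by $V_z\subset\Mer_z^{\nu}$ the $\Mer_z$-span of the vectors $\bv\circ\psi$, where $\psi$ runs through all the branches at $z$.
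\end{definition}

Let $J^*$ be the set of points of $J$ whose grand orbit contains no critical point of $f$. It is completely invariant, and $J\setminus J^*$ is countable. A grand orbit contains at most one cycle, so $J^*$ contains all but finitely many of the repelling periodic points.

\begin{lemma}\label{rank}
The dimension of $V_z$ takes the same value $r\geq1$ at all $z\in J^*$.
\end{lemma}

\begin{proof}
Let $r$ be the maximum of $\dim V_z$ on $J^*$. The function $L$ omits at most one value and has only countably many critical values, so there is a branch at some point of $J^*$. One coordinate of $\bv$ is $1$, so $r\geq1$.

Suppose $\dim V_z=r$, and choose branches $\psi_1,\ldots,\psi_r$ giving a basis, all defined on a disc $\Delta$ around $z$. Some $r\times r$ minor of $(\bv\circ\psi_1,\ldots,\bv\circ\psi_r)$ is not identically zero, so it has a nonzero germ at each point of $\Delta$. Hence the same branches give a basis of $V_{z'}$ for every $z'\in\Delta\cap J^*$.

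Now let $z$ be any point of $J^*$, and let $\sigma$ be the local inverse of $f$ sending $f(z)$ to $z$. If $\psi$ is a branch at $z$, then $\psi^+=\mu\cdot(\psi\circ\sigma)$ is a branch at $f(z)$ by (\ref{poincare}), and Lemma \ref{cocycle} gives
\begin{equation}\label{push}
(\bv\circ\psi^+)\circ f=A\cdot(\bv\circ\psi).
\end{equation}
As $A$ is invertible at $z$, we get $\dim V_{f(z)}\geq\dim V_z$. Finally, by Fact \ref{basic}(i) and the complete invariance of $J^*$, we have $f^n(\Delta\cap J^*)=J^*$ for large $n$.
\end{proof}

Let $z\in J^*$, and let $\psi_1,\ldots,\psi_r$ and $\Delta$ be as in the proof. Outside a discrete subset of $\Delta$, the values of the $\bv\circ\psi_i$ span an $r$-dimensional subspace of $\C^\nu$. The resulting map to the Grassmannian ${\rm Gr}(r,\nu)$ extends holomorphically to $\Delta$, since common zeros of the Pl\"ucker coordinates can be divided out. Its germ at $z$ depends only on $V_z$. We denote this germ by $W_z$, and its value at $z$ by $W(z)$. The proof of Lemma \ref{rank} shows two things.

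\smallskip
\noindent (a) For $z'\in J^*$ close enough to $z$, we have $W(z')=W_z(z')$.

\noindent (b) $W_{f(z)}\circ f=A\cdot W_z$ as germs at $z$. In particular $W(f(z))=A(z)W(z)$.

\smallskip
\noindent Indeed, (\ref{push}) gives an inclusion in (b), and the dimensions agree.

\subsection{The Spanning Theorem}

\begin{theorem}\label{spanning}
Suppose that $f$ is not exceptional. Then, for all $k$ and $D$, we have $V_z=\Mer_z^{\nu}$ at every $z\in J^*$.
\end{theorem}

\begin{proof}
We have to show that $r=\nu$. Choose a repelling periodic point $z_0\in J^*$, of period $s$. Put $F=f^s$, $d_1=d^s$ and $\rho=F'(z_0)$, and let $E$ be the Poincar\'e function of $F$ at $z_0$. Thus $E(\rho u)=F(E(u))$. Put
$$B(z)={\textstyle\bigwedge^r}\bigl(A(f^{s-1}(z))\cdots A(f(z))A(z)\bigr).$$
This is a polynomial matrix, invertible at each point of $J^*$. By (b), it takes a Pl\"ucker vector of $W(z)$ to one of $W(F(z))$.

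\smallskip
\noindent{\em Claim 1.} There are an entire map $\bp:\C\to\bigwedge^r\C^\nu$ and a constant $\kappa_0\neq0$ with the following properties. For $u$ near $0$, $\bp(u)$ is a Pl\"ucker vector of $W_{z_0}(E(u))$. For all $u$,
\begin{equation}\label{plucker}
\bp(\rho u)=\kappa_0\,B(E(u))\,\bp(u).
\end{equation}
Whenever $E(u)\in J^*$, the vector $\bp(u)$ is a Pl\"ucker vector of $W(E(u))$.

\noindent{\em Proof of Claim 1.} Near $0$, choose a holomorphic nowhere vanishing Pl\"ucker vector $\bp_0(u)$ of $W_{z_0}(E(u))$. By (b),
$$\bp_0(\rho u)=\kappa(u)B(E(u))\bp_0(u),$$
with $\kappa$ holomorphic and nowhere zero near $0$. Put $\kappa_0=\kappa(0)$. The product $h(u)=\prod_{j\geq1}\kappa_0/\kappa(\rho^{-j}u)$ converges near $0$ to a nowhere vanishing function, and $h(\rho u)=h(u)\kappa_0/\kappa(u)$. So $\bp=h\bp_0$ satisfies (\ref{plucker}) near $0$. As $|\rho|>1$ and $B\circ E$ is entire, (\ref{plucker}) extends $\bp$ to $\C$.

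Suppose $E(u)\in J^*$. For large $n$, the point $z'=E(\rho^{-n}u)$ is close to $z_0$, and it lies in $J^*$ because $F^n(z')=E(u)$. By (a), $\bp(\rho^{-n}u)$ is a Pl\"ucker vector of $W(z')$. Now apply (\ref{plucker}) $n$ times. \qed

By Fact \ref{basic}(i) there is $R\geq1$ such that the image under $E$ of the disc $|u|<R$ contains $J$. Put $R_n=R|\rho|^n$.

\smallskip
\noindent{\em Claim 2.} There is a constant $C$ such that, for all $n$, both $\log^+|E|$ and $\log^+\|\bp\|$ are at most $Cd_1^n$ on the disc $|u|\leq R_{n+1}$. For each $z\in J^*$, the equation $E(u)=z$ has at least $d_1^n$ distinct solutions with $|u|<R_n$.

\noindent{\em Proof of Claim 2.} Let $x_n$ and $y_n$ be the maxima of $\log^+|E|$ and $\log^+\|\bp\|$ on $|u|\leq R_n$. The functional equations give
$$x_{n+1}\leq d_1x_n+C_0,\qquad y_{n+1}\leq y_n+C_0(x_n+1)$$
for some constant $C_0$. So $x_n=O(d_1^n)$, and then $y_n=O(d_1^n)$.

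A point $z\in J^*$ has $d_1^n$ distinct preimages under $F^n$, since none of them is critical for $F^n$. Each lies in $J$, so is of the form $E(u')$ with $|u'|<R$, and then $E(\rho^nu')=z$. \qed

\smallskip
\noindent{\em Claim 3.} The ratios of the Pl\"ucker coordinates of $W_{z_0}$ are algebraic over $\C(z)$.

\noindent{\em Proof of Claim 3.} Let $p_\alpha,p_\beta$ be two coordinates of $\bp$, with $p_\beta\not\equiv0$. Fix an integer $T>2C/\log|\rho|$ and a set $S\subset J^*$ with $T^2$ elements. For $z\in S$ let $w(z)$ be a Pl\"ucker vector of $W(z)$. Since $(T+1)^2>T^2$, there are constants $c_{ij}$, not all zero, such that
$$\sum_{0\leq i,j\leq T}c_{ij}\,z^i\,w_\alpha(z)^j\,w_\beta(z)^{T-j}=0\qquad\hbox{for all }z\in S.$$
Consider the entire function
$$H=\sum_{0\leq i,j\leq T}c_{ij}\,E^i\,p_\alpha^j\,p_\beta^{T-j}.$$
By Claim 1 and homogeneity, $H$ vanishes on $E^{-1}(S)$. By Claim 2, it has at least $T^2d_1^n-1$ zeros in $0<|u|<R_n$, and $\log|H|\leq2CTd_1^n+O(1)$ on the circle $|u|=R_{n+1}$.

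If $H\not\equiv0$, divide it by a power of $u$ so that it does not vanish at $0$, and apply Jensen's formula on that circle. We obtain
$$(T^2d_1^n-1)\log|\rho|\leq2CTd_1^n+O(1)\qquad\hbox{as }n\to\infty,$$
against the choice of $T$. So $H\equiv0$. As $z=E(u)$ is a local coordinate at $u=0$, this is a nontrivial polynomial relation between $z$ and the ratio in question. \qed

By Claim 3, the subspace $V_{z_0}$ has a basis with entries in the field of germs algebraic over $\C(z)$. Suppose that $r<\nu$. Then some nonzero linear form with algebraic coefficients $e_1(z),\ldots,e_\nu(z)$ vanishes on $V_{z_0}$. Apply it to $\bv\circ\psi$, for a branch $\psi$ at $z_0$. Writing $v_i$ for the coordinates of $\bv$, we get
$$\sum_i e_i(L(u))\,v_i(u)=0$$
near $\psi(z_0)$. The $e_i\circ L$ are algebraic over $\C(L)$ and not all zero, and the $v_i$ are distinct monomials in $L',\ldots,L^{(k+1)}$. Hence $L,L',\ldots,L^{(k+1)}$ are algebraically dependent over $\C$. By Fact \ref{ritt}, $f$ is exceptional, a contradiction.
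\end{proof}

The open set $L^{-1}(\Omega)$ may be disconnected. In the next statement the equation is required to hold on all of it.

\begin{corollary}\label{noequation}
Suppose that $f$ is not exceptional. Let $\omega\not\equiv0$ be holomorphic on $\Omega$, and put $Y=(\omega\circ L)\,L'$. Then there is no nonzero $Q\in\C[X_0,\ldots,X_k]$ with $Q(Y,Y',\ldots,Y^{(k)})=0$ on $L^{-1}(\Omega)$.
\end{corollary}

\begin{proof}
Suppose $Q$ exists. Give $X_i$ the weight $i+1$, and let $D$ bound the weights of the monomials of $Q$. By the chain rule, $Y^{(i)}$ is the sum of $(\omega\circ L)L^{(i+1)}$ and a polynomial of weight $i+1$ in $L',\ldots,L^{(i)}$ whose coefficients are holomorphic functions on $\Omega$ composed with $L$. Substituting in $Q$ gives a row vector ${\bf b}$, holomorphic on $\Omega$, such that
$${\bf b}(L(u))\cdot\bv(u)=0\qquad\hbox{for all }u\in L^{-1}(\Omega).$$
Where $\omega(z)\neq0$ the substitution is triangular and invertible, so ${\bf b}(z)\neq0$. The zeros of $\omega$ are discrete, because $\Omega$ is connected.

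By Theorem \ref{spanning} there are a disc $\Delta$ centred on $J^*$ and branches $\psi_1,\ldots,\psi_\nu$ on $\Delta$ such that $\det(\bv\circ\psi_1,\ldots,\bv\circ\psi_\nu)\not\equiv0$. The open set $\Delta\cap\Omega$ is nonempty, so it contains a point $z$ where neither $\omega$ nor this determinant vanishes. The nonzero form ${\bf b}(z)$ then kills a basis of $\C^\nu$, which is absurd.
\end{proof}

\section{The Mandelbrot set}

\subsection{The setting}

Throughout this section we fix a family
$$f_t(z)=z^d+c_{d-1}(t)z^{d-1}+\cdots+c_0(t),\qquad d\geq2,\quad c_i\in\C[t],$$
and a marked point $a\in\C[t]$. We put $a_n(t)=f_t^n(a(t))$, and we assume that $a$ is {\em active}, by which we mean that the degrees of the $a_n$ are unbounded. Let $g_t$ be the Green function of $f_t$, and put
$$G(t)=g_t(a(t)),\qquad M=\{t\in\C: G(t)=0\}.$$
So $M$ is the set of parameters at which the orbit of $a(t)$ is bounded.

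The B\"ottcher function $\varphi_t(z)=z+O(1)$, which satisfies $\varphi_t\circ f_t=\varphi_t^d$, is holomorphic in $(t,z)$ on the region $|z|>4(1+\sum|c_i(t)|)$, and there $\log|\varphi_t|=g_t$. It follows that the continuous function $G$ is harmonic where it is positive. Hence
$$\theta=2\,\frac{\partial G}{\partial t}$$
is holomorphic on $\C\setminus M$. Choose $\ell$ such that $\deg a_\ell$ is positive and larger than every $\deg c_i$. For large $|t|$ we may then define
$$\Phi(t)=\varphi_t(a_\ell(t)),$$
and we have $\log|\Phi|=d^\ell G$ and $\Phi'/\Phi=d^\ell\theta$. Increasing $\ell$ only replaces $\Phi$ by a power.

When $f_t(z)=z^2+t$ and $a(t)=t$, the set $M$ is the Mandelbrot set and $\Phi=\Phi_{\rm Man}^{2^\ell}$, by \cite{DH}.

\begin{lemma}\label{topology}
The set $M$ is compact and nonempty, $\C\setminus M$ is connected, and $\partial M$ has no isolated points.
\end{lemma}

\begin{proof}
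As $G\to\infty$ at infinity, $M$ is compact. If it were empty, $G$ would be a nonconstant positive harmonic function on $\C$. By the maximum principle, $\{G>0\}$ has no bounded component. If $t_1$ were isolated in $\partial M$, then $G$ would be positive and harmonic on a punctured disc around $t_1$. Being continuous, it would be harmonic on the full disc, with a strict minimum at the centre.
\end{proof}

\begin{lemma}\label{exceptional}
Either $f_t$ is exceptional for only finitely many $t$, or it is exceptional for all $t$ and $\Phi$ is algebraic over $\C(t)$.
\end{lemma}

\begin{proof}
Put $b=-c_{d-1}/d$. The polynomial $f_t(z+b(t))-b(t)$ is monic and centred, with coefficients polynomial in $t$. Only finitely many monic centred polynomials of degree $d$ are exceptional. So if infinitely many $f_t$ are exceptional, this polynomial is a fixed exceptional one. Its B\"ottcher function $\varphi$ is algebraic, and $\Phi=\varphi(a_\ell-b)$.
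\end{proof}

\subsection{Reduction to a single polynomial}

The next proposition is the part of the similarity theorem (\cite{Tan}, \cite{FG}) that we need. We include a proof, since we do not assume any transversality.

\begin{proposition}\label{similarity}
Let $\Delta$ be a disc centred at a point $t_1\in\partial M$. There are $t_0\in\Delta$, integers $j\geq0$ and $p\geq1$, and a generalized Poincar\'e function $L$ of $f_{t_0}^p$, with multiplier $\mu$, such that
$$a_{j+pn}(t_0+\mu^{-n}u)\longrightarrow L(u)\qquad\hbox{as }n\to\infty,$$
locally uniformly for $u\in\C$.
\end{proposition}

\begin{proof}
Take two distinct repelling periodic points of $f_{t_1}$, and a common multiple $p$ of their periods. After shrinking $\Delta$, they continue holomorphically to distinct repelling fixed points $q_1(t),q_2(t)$ of $f_t^p$, for $t\in\Delta$. The functions $(a_n-q_1)/(q_2-q_1)$ are bounded at $t_1$ and tend to infinity on the nonempty open set $\Delta\setminus M$. So they do not form a normal family, and by Montel's theorem one of them takes the value $0$ or $1$. Thus $a_j(t_0)=q(t_0)$ for some $j$, some $t_0\in\Delta$ and some $q\in\{q_1,q_2\}$. Moreover $a_j\not\equiv q$, as $\Delta\not\subset M$.

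Let $\lambda(t)$ be the multiplier and $L_t$ the Poincar\'e function of $f_t^p$ at $q(t)$. Near $t_0$ we can write $a_j(t)=L_t(w(t))$, where $w$ is holomorphic and
$$w(t)=c(t-t_0)^m(1+O(t-t_0)),\qquad c\neq0,\quad m\geq1.$$
Then $a_{j+pn}(t)=L_t(\lambda(t)^nw(t))$. Choose $\mu$ with $\mu^m=\lambda(t_0)$, and put $t=t_0+\mu^{-n}u$. Since $n|\mu|^{-n}\to0$, we have $(\lambda(t)/\lambda(t_0))^n\to1$, and so $\lambda(t)^nw(t)\to cu^m$, locally uniformly in $u$. We take $L(u)=L_{t_0}(cu^m)$.
\end{proof}

For $\alpha=(\alpha_0,\ldots,\alpha_k)$ we write $y^\alpha=\prod_i(y^{(i)})^{\alpha_i}$. Consider an equation
\begin{equation}\label{ade}
\sum_{\alpha\in I}b_\alpha(t)\,y^\alpha=0,
\end{equation}
where $I$ is finite and nonempty and the $b_\alpha$ are nonzero meromorphic functions on a connected open set ${\cal O}$.

\begin{lemma}\label{limit}
Let $t_0\in{\cal O}$ be neither a zero nor a pole of any $b_\alpha$. Let $y_n$ be holomorphic solutions of (\ref{ade}) on open subsets of ${\cal O}$, and let $s_n,\varepsilon_n\in\C^*$ with $\varepsilon_n\to0$. Let $U\subset\C$ be open. Suppose that, on each compact subset of $U$, the functions $Y_n(u)=s_ny_n(t_0+\varepsilon_nu)$ are defined for large $n$ and converge uniformly to a function $Y$. Then there is a nonzero $Q\in\C[X_0,\ldots,X_k]$ with $Q(Y,\ldots,Y^{(k)})=0$ on the whole of $U$.
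\end{lemma}

\begin{proof}
We have
$$\sum_{\alpha\in I}b_\alpha(t_0+\varepsilon_nu)\,\tau_{\alpha,n}\,Y_n^\alpha=0,\qquad\hbox{where }\ \tau_{\alpha,n}=\prod_i(s_n\varepsilon_n^i)^{-\alpha_i}.$$
Divide by $\max_\alpha|\tau_{\alpha,n}|$. Along a subsequence, which does not depend on $u$, the normalized numbers $\tau_{\alpha,n}$ converge to limits $\tau_\alpha$ that are not all zero. The derivatives of $Y_n$ converge to those of $Y$, so $\sum_\alpha b_\alpha(t_0)\tau_\alpha Y^\alpha=0$ on $U$.
\end{proof}

\subsection{Hypertranscendence}

\begin{theorem}\label{main}
If every $f_t$ is exceptional, then $\Phi$ is algebraic over $\C(t)$. Otherwise the following hold.\\
(i) Let ${\cal O}\subset\C$ be a connected open set meeting $\partial M$. Then there is no equation (\ref{ade}), with coefficients meromorphic on ${\cal O}$, which is satisfied by $\theta$ on all of ${\cal O}\setminus M$.\\
(ii) The function $\Phi$ satisfies no nontrivial algebraic differential equation with coefficients meromorphic on $\C$.
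\end{theorem}

\begin{proof}
The first assertion is in Lemma \ref{exceptional}. So assume that only finitely many $f_t$ are exceptional.

(i) Suppose that $\theta$ satisfies (\ref{ade}) on ${\cal O}\setminus M$. The exceptional parameters in ${\cal O}$, together with the zeros and poles of the $b_\alpha$, form a closed discrete subset of ${\cal O}$. By Lemma \ref{topology}, some disc $\Delta\subset{\cal O}$ centred on $\partial M$ avoids this subset. Apply Proposition \ref{similarity} to $\Delta$, and put $f=f_{t_0}^p$. This polynomial is not exceptional. Let $g=g_{t_0}$ and $\Omega$ be its Green function and its basin of infinity.

Write $t_n(u)=t_0+\mu^{-n}u$. By Fact \ref{basic}(ii),
$$G_n(u):=d^{\,j+pn}\,G(t_n(u))=g_{t_n(u)}\bigl(a_{j+pn}(t_n(u))\bigr)\longrightarrow g(L(u)),$$
locally uniformly on $\C$. On a compact subset of $U=L^{-1}(\Omega)$ the limit is positive. So, for large $n$, this subset is sent by $t_n$ into ${\cal O}\setminus M$, and $G_n$ is harmonic near it. Locally uniform convergence of harmonic functions implies that of their derivatives. Hence
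$$d^{\,j+pn}\mu^{-n}\,\theta(t_n(u))=2\,\frac{\partial G_n}{\partial u}\longrightarrow\omega(L(u))\,L'(u),\qquad\hbox{where }\ \omega=2\,\frac{\partial g}{\partial z},$$
locally uniformly on $U$. The function $\omega$ is holomorphic on $\Omega$ and not identically zero. By Lemma \ref{limit}, $(\omega\circ L)L'$ satisfies a nontrivial equation with constant coefficients on all of $L^{-1}(\Omega)$. This contradicts Corollary \ref{noequation}.

(ii) If $\Phi$ were differentially algebraic over the field of meromorphic functions on $\C$, then so would be $\theta=d^{-\ell}\Phi'/\Phi$, for large $|t|$. As $\C\setminus M$ is connected, the equation for $\theta$ would hold on all of $\C\setminus M$. This contradicts (i) with ${\cal O}=\C$.
\end{proof}

\begin{corollary}\label{mandelbrot}
The map $\Phi_{\rm Man}$ satisfies no nontrivial algebraic differential equation with coefficients meromorphic on $\C$. Its inverse, which maps the complement of the closed unit disc conformally onto the complement of the Mandelbrot set, is hypertranscendental.
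\end{corollary}

\begin{proof}
The polynomial $z^2+t$ is exceptional only for $t=0$ and $t=-2$, and $\Phi$ is a power of $\Phi_{\rm Man}$. So Theorem \ref{main}(ii) gives the first assertion. The second follows, since the inverse of a differentially algebraic germ is differentially algebraic.
\end{proof}

\begin{remark}{\rm
For a family over an arbitrary affine curve, the set $\{G>0\}$ can have several components. Our argument needs an equation on all the components near a boundary point, and we make no claim about an individual component in that generality.}
\end{remark}

\section{Kolchin closure versus Zariski closure}

Let $K$ be the function field of a smooth projective complex curve. Let $\partial$ be a nonzero $\C$-derivation of $K$, extended in the unique way to $\Kb$. Let $f\in K(z)$ have degree at least $2$. Recall that $f$ is {\em isotrivial} if it is conjugate over $\Kb$ to an element of $\C(z)$, and {\em Latt\`es} if it is a finite quotient of a self-map of an elliptic curve over $\Kb$. We write $\hat h$ for the canonical height of $f$, and put $\hat h(x)=\sum_i\hat h(x_i)$ for $x\in\Kb^m$. Preperiodic points have height $0$.

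In the isotrivial case, the preperiodic points become constants after a M\"obius transformation, so they satisfy a common equation of order $1$. In the Latt\`es case they are images of torsion points, so they satisfy a common equation by \cite{Manin}. We show that these are the only cases.

\subsection{Isolated solutions}

Fix a place $v$ of $K$ and a uniformizer $t\in K$. Let $\C_v$ be the completion of the algebraic closure of $K_v=\C((t))$. Its elements are the series $\sum c_\gamma t^\gamma$ with rational exponents and finitely many terms below any bound. We write $\val$ for the valuation.

The derivation $\delta=t\,d/dt$ acts termwise on $\C_v$. It satisfies $\val(\delta u)\geq\val(u)$, so differential polynomials define continuous functions on $\C_v^m$. On $K$ we have $\delta=c\,\partial$ for some $c\in K^*$, so a nonzero differential polynomial in $\partial$ can be rewritten as a nonzero one in $\delta$. Every $K$-embedding $\Kb\to\C_v$ commutes with $\delta$, since derivations extend uniquely to algebraic extensions.

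The next lemma is a form of the classical indicial polynomial argument. Related statements are found in \cite{Kolchin59} and \cite{ADHtrans}.

\begin{lemma}\label{perfect}
Let $S\subset\C_v$ be nonempty and without isolated points. Then no nonzero differential polynomial over $\C_v$ in $m$ variables vanishes on $S^m$.
\end{lemma}

\begin{proof}
By treating one variable at a time, we may assume that $m=1$. Suppose that $P\neq0$ vanishes on $S$, and take $P$ of minimal total degree. It is not constant, so one of its partial derivatives with respect to $y,\delta y,\ldots$ is a nonzero polynomial. By minimality, this derivative does not vanish at some $x\in S$. Thus
$$P(x+u)=\sum_ie_i\,\delta^iu+R(u),$$
where the $e_i\in\C_v$ are not all zero and every monomial of $R$ has degree at least $2$.

Let $\beta=\min_i\val(e_i)$, let $\bar e_i$ be the coefficient of $t^\beta$ in $e_i$, and put $\chi(X)=\sum_i\bar e_iX^i$. This is a nonzero polynomial. If $u$ has leading term $ct^\gamma$, the coefficient of $t^{\beta+\gamma}$ in $\sum e_i\delta^iu$ is $c\,\chi(\gamma)$. On the other hand $\val(R(u))\geq2\gamma-C$ for $\gamma\geq0$, with $C$ independent of $u$. So $P(x+u)\neq0$ as soon as $u\neq0$ and $\gamma$ is large enough. Then $x$ is isolated in $S$, a contradiction.
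\end{proof}

\subsection{Points of small height}

Let $\mu_v$ be the equilibrium measure of $f$ on the Berkovich projective line over $\C_v$. Its support is the Berkovich Julia set. Let $J_v$ be the set of points of $\C_v$ lying in this support. We use three known results.

\begin{fact}\label{known}
(i) {\rm (McMullen \cite{McM}, Section 2.)} If the multipliers of all the periodic points of $f$ belong to $\C$, then $f$ is isotrivial or Latt\`es.\\
(ii) {\rm (\cite{BR}, Chapter 10; \cite{Ben}, Chapters 5 and 8.)} If $f$ has a repelling periodic point in $\mathbb{P}^1(\C_v)$, then $J_v$ is nonempty and has no isolated points.\\
(iii) {\rm (Faber \cite{Faber}, Gubler \cite{Gubler}.)} Let $(x_i)$ be a net in $(\mathbb{P}^1)^m(\Kb)$ which eventually leaves every proper Zariski closed subset, and such that $\hat h(x_i)\to0$. Then the Galois orbits of the $x_i$ equidistribute, in the Berkovich space of $(\mathbb{P}^1)^m$ over $\C_v$, to the canonical measure of $f\times\cdots\times f$. The image of this measure in the product of $m$ Berkovich lines is $\mu_v^{\otimes m}$ {\rm (\cite{CL}, Section 2).}
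\end{fact}

\begin{theorem}\label{small}
Suppose that $f$ is neither isotrivial nor Latt\`es. Let $P$ be a nonzero differential polynomial over $\Kb$ in $m$ variables. Then there is $\varepsilon>0$ such that
$$\{x\in\Kb^m:\ P(x)=0,\ \hat h(x)<\varepsilon\}$$
is not Zariski dense in $\Kb^m$. In particular, this set is finite when $m=1$.
\end{theorem}

\begin{proof}
Multiplying $P$ by its Galois conjugates, we may assume that its coefficients lie in $K$. By Fact \ref{known}(i), some multiplier is a nonconstant algebraic function, and so has a pole. Hence there is a place $v$ such that $f$ has a repelling periodic point over $\C_v$. By Fact \ref{known}(ii) and Lemma \ref{perfect}, $P$ does not vanish at some point $(z_1,\ldots,z_m)\in J_v^m$. By continuity, there are open discs $U_j\subset\C_v$ around the $z_j$ such that $P$ has no zero in $U=U_1\times\cdots\times U_m$.

Suppose the theorem fails. For each $\varepsilon>0$ and each proper Zariski closed set $Z$, choose a zero of $P$ outside $Z$ of height less than $\varepsilon$. These points form a net as in Fact \ref{known}(iii). The open Berkovich disc defined by $U_j$ has positive $\mu_v$-measure, because it contains $z_j$. So the open Berkovich polydisc defined by $U$ has positive measure for the limit. Hence $\iota(x)\in U$ for some point $x$ of the net and some $K$-embedding $\iota:\Kb\to\C_v$. But $P(\iota(x))=\iota(P(x))=0$, a contradiction.
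\end{proof}

\begin{corollary}\label{closure}
Suppose that $f$ is neither isotrivial nor Latt\`es, and let $X\subset\Kb^m$ be Kolchin closed. Then, for small enough $\varepsilon>0$, the Zariski closure of
$$X_\varepsilon=\{x\in X:\hat h(x)<\varepsilon\}$$
is contained in $X$. In particular, every set of $m$-tuples of preperiodic points has the same Kolchin closure and Zariski closure in $\Kb^m$.
\end{corollary}

\begin{proof}
By Noetherianity, the Zariski closure of $X_\varepsilon$ is the same for all small $\varepsilon$. Let $Y$ be one of its irreducible components, so that $Y\cap X_\varepsilon$ is Zariski dense in $Y$ for every $\varepsilon>0$. Let $P$ be a differential polynomial vanishing on $X$. We must show that $P$ vanishes on $Y$. This is clear if $Y$ is a point, so let $r=\dim Y\geq1$, and let $\pi:Y\to\mathbb{A}^r$ be a dominant coordinate projection.

By Kolchin's irreducibility theorem (\cite{Kolchin}, Chapter IV, Proposition 10), the radical differential ideal generated by the ideal of $Y$ is prime. Let $\eta$ be a generic zero of it. Every differential polynomial over $\Kb$ that vanishes at $\eta$ vanishes on $Y$. In particular $\eta$ is Zariski generic in $Y$, so $\eta$ and its derivatives are algebraic over the differential field $\Kb\langle\pi(\eta)\rangle$.

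Suppose $P(\eta)\neq0$. Clearing denominators in the minimal equation of $P(\eta)$ over that field, we find differential polynomials $Q\neq0$ and $H$ over $\Kb$ with $Q(\pi(\eta))=H(\eta)P(\eta)$. This identity holds on $Y$. So $Q$ vanishes on $\pi(Y\cap X_\varepsilon)$, which is Zariski dense in $\Kb^r$ and consists of points of height less than $\varepsilon$. As $\varepsilon$ is arbitrary, this contradicts Theorem \ref{small}. Hence $P(\eta)=0$, and $P$ vanishes on $Y$.

For the last assertion, take for $X$ the Kolchin closure of the given set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADH} B. Adamczewski, T. Dreyfus and C. Hardouin, Hypertranscendence and linear difference equations, J. Amer. Math. Soc. 34 (2021), 475-503.

\bibitem{AB} M. Aschenbrenner and W. Bergweiler, Julia's equation and differential transcendence, Illinois J. Math. 59 (2015), 277-294.

\bibitem{ADHtrans} M. Aschenbrenner, L. van den Dries and J. van der Hoeven, Dimension in the realm of transseries, in {\em Ordered algebraic structures and related topics}, Contemp. Math. 697, AMS, 2017.

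\bibitem{BD} M. Baker and L. DeMarco, Preperiodic points and unlikely intersections, Duke Math. J. 159 (2011), 1-29.

\bibitem{BR} M. Baker and R. Rumely, {\em Potential theory and dynamics on the Berkovich projective line}, Math. Surveys and Monographs 159, AMS, 2010.

\bibitem{BB} P.-G. Becker and W. Bergweiler, Hypertranscendency of conjugacies in complex dynamics, Math. Ann. 301 (1995), 463-468.

\bibitem{Ben} R. Benedetto, {\em Dynamics in one non-archimedean variable}, Graduate Studies in Mathematics 198, AMS, 2019.

\bibitem{Berg} W. Bergweiler, Solution of a problem of Rubel concerning iteration and algebraic differential equations, Indiana Univ. Math. J. 44 (1995), 257-268.

\bibitem{BoR} M. Boshernitzan and L. A. Rubel, Coherent families of polynomials, Analysis 6 (1986), 339-389.

\bibitem{Buium} A. Buium, Intersections in jet spaces and a conjecture of S. Lang, Ann. of Math. 136 (1992), 557-567.

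\bibitem{CL} A. Chambert-Loir, Mesures et \'equidistribution sur les espaces de Berkovich, J. Reine Angew. Math. 595 (2006), 215-235.

\bibitem{DF} L. Di Vizio and G. Fernandes, A Galoisian proof of Ritt theorem on the differential transcendence of Poincar\'e functions, arXiv:2102.08268.

\bibitem{DH} A. Douady and J. H. Hubbard, It\'eration des polyn\^omes quadratiques complexes, C. R. Acad. Sci. Paris 294 (1982), 123-126.

\bibitem{DFG} R. Dujardin, C. Favre and T. Gauthier, When do two rational functions have locally biholomorphic Julia sets?, Trans. Amer. Math. Soc. 376 (2023), 1601-1624.

\bibitem{Faber} X. Faber, Equidistribution of dynamically small subvarieties over the function field of a curve, Acta Arith. 137 (2009), 345-389.

\bibitem{FG} C. Favre and T. Gauthier, {\em The arithmetic of polynomial dynamical pairs}, Annals of Mathematics Studies 214, Princeton University Press, 2022.

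\bibitem{Fer} G. Fernandes, A survey on the hypertranscendence of the solutions of the Schr\"oder's, B\"ottcher's and Abel's equations, arXiv:2102.12168.

\bibitem{Gubler} W. Gubler, Equidistribution over function fields, Manuscripta Math. 127 (2008), 485-510.

\bibitem{Hr} E. Hrushovski, The Mordell-Lang conjecture for function fields, J. Amer. Math. Soc. 9 (1996), 667-690.

\bibitem{Kolchin59} E. R. Kolchin, Rational approximation to solutions of algebraic differential equations, Proc. Amer. Math. Soc. 10 (1959), 238-244.

\bibitem{Kolchin} E. R. Kolchin, {\em Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{Manin} Yu. I. Manin, Rational points of algebraic curves over function fields, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963), 1395-1440.

\bibitem{McM} C. McMullen, Families of rational maps and iterative root-finding algorithms, Ann. of Math. 125 (1987), 467-493.

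\bibitem{Milnor} J. Milnor, {\em Dynamics in one complex variable}, third edition, Annals of Mathematics Studies 160, Princeton University Press, 2006.

\bibitem{Ritt} J. F. Ritt, Transcendental transcendency of certain functions of Poincar\'e, Math. Ann. 95 (1926), 671-682.

\bibitem{Tan} Tan Lei, Similarity between the Mandelbrot set and Julia sets, Comm. Math. Phys. 134 (1990), 587-617.

\end{thebibliography}

\end{document}
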